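\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pr}{\operatorname{pr}}

\title[Measure reducibility above $E_0$]{Measure reducibility above $E_0$: \\ strong ergodicity and minimal equivalence relations}
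\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{03E15, 37A20, 37A40, 46B85}
\keywords{Countable Borel equivalence relations; Coarse embeddings; Hyperfiniteness; Measure reducibility; Spectral gap; Strong ergodicity}

\begin{document}

\begin{abstract}
We construct a countable Borel equivalence relation which is not measure hyperfinite and which lies above no minimal relation with this property. Thus the successors of $E_0$ do not form a basis for the relations strictly above $E_0$ under measure reducibility, and every such basis contains an infinite strictly decreasing sequence. We also show that no relation below our example carries a nonatomic strongly ergodic measure, so that strong ergodicity is not the only obstruction to measure hyperfiniteness. The example is generated by an explicit free measure preserving action of $\F_2$ on a Cantor space. Finally, we prove that every nonamenable countable group has a free Borel action whose orbit equivalence relation has the same properties.
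\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Following \cite{JKL02, CM17}, a countable Borel equivalence relation $\cR$ on a standard Borel space $Y$ is \emph{measure hyperfinite} if every Borel probability measure on $Y$ has a conull Borel set on which $\cR$ is hyperfinite. It is \emph{measure reducible} to $\cS$, written $\cR \leq_M \cS$, if every such measure has a conull Borel set on which $\cR$ is Borel reducible to $\cS$. Let $E_0$ be the relation of eventual equality on $2^\N$. By \cite{HKL90}, $E_0$ is Borel reducible to every nonsmooth Borel equivalence relation, and by \cite{DJK94}, the countable relations $\cR \leq_M E_0$ are exactly the measure hyperfinite ones. The \emph{basis problem} asks what comes next. Here a \emph{basis} is a family of relations that are not measure hyperfinite, such that every relation that is not measure hyperfinite lies above one of its members.

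Conley and Miller \cite{CM17} proved that every basis is uncountable. Their argument left open the existence of \emph{successors} of $E_0$, that is, of relations that are $\leq_M$-minimal among those that are not measure hyperfinite. A successor was constructed recently in \cite{MH26}. After these two results, one may still hope for a canonical, though uncountable, solution of the basis problem.

\smallskip
\noindent\textbf{Question 1.} Does every countable Borel equivalence relation that is not measure hyperfinite lie above a successor of $E_0$?
\smallskip

This question is tied to strong ergodicity. Following \cite{Sc80}, a quasi-invariant probability measure $\mu$ is \emph{strongly ergodic} for $\cR$ if every sequence of almost invariant sets is asymptotically null or conull. A relation that carries a nonatomic strongly ergodic measure is not measure hyperfinite. In the other direction, if there are only countably many classes of ergodic quasi-invariant measures for which $\cR$ is not hyperfinite, then all of them are strongly ergodic \cite[Proposition 2.4.10]{CM17}. In general, one can disintegrate a measure that is not strongly ergodic over a hyperfinite quotient. Jones and Schmidt \cite[Problem 4.3]{JS87} asked whether a suitable quotient always produces strongly ergodic components. Ioana and Spaas \cite{IS19, IS21} showed that it does not. This does not exclude that a strongly ergodic measure can be found in some other way.

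\smallskip
\noindent\textbf{Question 2.} Does every countable Borel equivalence relation that is not measure hyperfinite carry a nonatomic strongly ergodic measure?
\smallskip

To our knowledge both questions were open. We answer them in the negative with a single example. For every prime $q \geq 5$, we define in Section \ref{section:extension} a free continuous action of $\F_2$ on a Cantor space $X$ that preserves a probability measure. We denote its orbit equivalence relation by $\cE = \cE_q$. This relation is treeable and is not measure hyperfinite.

Our results hold for a quasi-order that is weaker than $\leq_M$. We write $\cR \preceq \cS$ if every Borel probability measure on the domain of $\cR$ has a conull Borel set on which there is a countable-to-one Borel homomorphism from $\cR$ to $\cS$. This holds when $\cR$ is Borel reducible to $\cS$, measure reducible to $\cS$, or contained in $\cS$.

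\begin{mainthm}\label{main:splitting}
Let $\cR \preceq \cE$ be a countable Borel equivalence relation that is not measure hyperfinite. Then there is an uncountable family $(B_i)_{i \in I}$ of pairwise disjoint $\cR$-invariant Borel sets with the following properties:
\begin{itemize}
\item[$(\rm i)$] None of the relations $\cR|_{B_i}$ is measure hyperfinite.
\item[$(\rm ii)$] If $\cS$ is any countable Borel equivalence relation that is not measure hyperfinite, then $\cS \preceq \cR|_{B_i}$ for at most countably many $i \in I$.
\end{itemize}
In particular, $\cR \not\preceq \cR|_{B_i}$ for all but countably many $i \in I$.
\end{mainthm}

\begin{maincor}\label{main:basis}
No successor of $E_0$ is measure reducible to $\cE$. Every basis, with respect to either measure reducibility or Borel reducibility, contains an infinite strictly decreasing sequence. In particular, no basis is an antichain, and no basis is minimal under inclusion.
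\end{maincor}

Theorem \ref{main:splitting} rests on two properties of $\cE$. The first one answers Question 2 and provides the sets $B_i$.

\begin{mainthm}\label{main:noSE}
No countable Borel equivalence relation $\cR \preceq \cE$ carries a nonatomic strongly ergodic measure.
\end{mainthm}

The action on $X$ is an extension of the profinite action of $\F_2$ along the tower of Arzhantseva, Guentner and \v{S}pakula \cite{AGS12}, whose finite quotients embed coarsely and uniformly into Hilbert space. We play these embeddings against the spectral gap characterization of strong ergodicity due to Houdayer, Marrakchi and Verraedt \cite{HMV19}. It is essential here that their theorem covers measures of type ${\rm III}$. The principle that expansion obstructs coarse embeddings is due to Gromov, and it was extended to asymptotic expanders and strongly ergodic actions in \cite{KLVZ21, LVZ23}. The construction of \cite{AGS12} also appears in \cite{CB26}, where a countable relation strictly between $E_0$ and $\R^\N/\ell^1$ is produced.

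The second property is a rigidity statement, which gives item $(\rm ii)$. Given a quasi-invariant measure $\mu$ for $\cS$, let $\Hom(\cS,\mu;\cE)$ be the set of countable-to-one Borel homomorphisms from $\cS$ to $\cE$ that are defined on an invariant conull Borel set. We identify maps that agree almost everywhere, and we use the metric $d_\mu(\varphi,\psi) = \mu(\{\varphi \neq \psi\})$.

\begin{mainthm}\label{main:separable}
Let $\cS$ be a countable Borel equivalence relation and $\mu$ an ergodic quasi-invariant measure such that $\cS$ is not $\mu$-hyperfinite. Then $(\Hom(\cS,\mu;\cE), d_\mu)$ is separable.
\end{mainthm}

This is a form of the \emph{projective separability} that Conley and Miller \cite{CM17} introduced and established for $\mathrm{SL}_2(\Z) \curvearrowright \R^2/\Z^2$. Our deduction of Theorem \ref{main:splitting} from Theorems \ref{main:noSE} and \ref{main:separable} follows their strategy. The difficulty is to have both properties at once. The invariant measure on the torus is strongly ergodic. The profinite action, on the other hand, commutes with a continuum of right translations, so it fails Theorem \ref{main:separable}. Our main new ingredient is an extension of the profinite action by $q$-adic baker's transformations. It has a finite coloring such that a point is determined by the colors along \emph{any} three-ended subtree of its orbit (Theorem \ref{theorem:tripod}).

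The colors of this extension also contain enough independence to transfer the example to other groups.

\begin{maincor}\label{main:groups}
Every nonamenable countable group has a free Borel action whose orbit equivalence relation is not measure hyperfinite, carries no nonatomic strongly ergodic measure and lies above no successor of $E_0$.
\end{maincor}

Our argument uses the absence of strongly ergodic measures in an essential way, and it leaves the following problem open.

\begin{problem}
Does every countable Borel equivalence relation that carries a nonatomic strongly ergodic measure lie above a successor of $E_0$?
\end{problem}

\tableofcontents

\section{Preliminaries}

\subsection{Conventions}
Throughout, a \emph{relation} is a countable Borel equivalence relation on a standard Borel space, and a \emph{measure} is a Borel probability measure. A \emph{homomorphism} from $\cR$ to $\cS$ is a Borel map that sends $\cR$-equivalent points to $\cS$-equivalent points. By \cite{FM77}, every relation $\cR$ is the orbit relation of a countable group of Borel automorphisms, which we enumerate as $(g_i)_{i \geq 1}$. For every measure $\mu$, the measure $\mu^* = \sum_i 2^{-i} (g_i)_*\mu$ is quasi-invariant and has the same invariant null sets as $\mu$. If $\mu$ is quasi-invariant, every conull Borel set contains an invariant conull Borel set.

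The quasi-order $\preceq$ is transitive, as one sees by pushing measures forward.

\subsection{Hyperfiniteness}
A relation is \emph{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. It is \emph{$\mu$-hyperfinite} if it is hyperfinite on a $\mu$-conull Borel set. We use the following standard facts.

\begin{itemize}
\item[(H1)] Hyperfiniteness passes to Borel subrelations and to restrictions, and it pulls back under countable-to-one homomorphisms. If $\cR$ is hyperfinite on each of countably many Borel sets, then it is hyperfinite on the saturation of their union \cite[Section 5]{DJK94}.
\item[(H2)] An increasing union of a sequence of $\mu$-hyperfinite relations is $\mu$-hyperfinite (Dye and Krieger, see \cite[Theorem 6.11]{KM04}).
\item[(H3)] If every component of a locally finite acyclic Borel graph has at most two ends, then its connectedness relation is hyperfinite \cite[Section 3]{JKL02}.
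\item[(H4)] The orbit relation of a free action of a nonamenable countable group that preserves $\mu$ is not $\mu$-hyperfinite \cite[Proposition 1.7]{JKL02}.
\end{itemize}

By (H1), if $\cR \preceq \cS$ and $\cS$ is measure hyperfinite, then so is $\cR$. The next two lemmas are known in various forms (see \cite{CM17}). We include proofs of the versions that we use.

\begin{lemma}\label{lemma:approximation}
Let $\cR$ be a relation on $Y$, $\mu$ a measure and $\delta > 0$. Let $\cS_n \subset \cR$ be Borel subrelations such that
$$\forall i \geq 1, \quad \lim_n \mu(\{ y : (y,g_i y) \notin \cS_n\}) = 0.$$
Assume that each $\cS_n$ is hyperfinite on a Borel set $D_n$ with $\mu(D_n) \geq \delta$. Then $\cR$ is hyperfinite on a Borel set of measure at least $\delta$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which the displayed measures are summable for every $i$. The relations $\cS'_N = \bigcap_{n \geq N} \cS_n$ increase with $N$. By the Borel--Cantelli lemma, their union agrees with $\cR$ on a conull Borel set. The set $D = \limsup_n D_n$ has measure at least $\delta$. For every $N$, we have $D \subset \bigcup_{n \geq N} D_n$, so $\cS'_N$ is hyperfinite on $D$ by (H1). We conclude by applying (H2) on $D$.
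\end{proof}

\begin{lemma}\label{lemma:fibers}
Let $\cR$ be a relation on $Y$ and $\pi : Y \to W$ an $\cR$-invariant Borel map to a standard Borel space. Let $\mu = \int_W \mu_w \rd(\pi_*\mu)(w)$ be the disintegration of a measure $\mu$. If $\cR$ is $\mu_w$-hyperfinite for almost every $w$, then $\cR$ is $\mu$-hyperfinite.
\end{lemma}

\begin{proof}
Fix a countable algebra $\cA$ that generates the Borel $\sigma$-algebra of $Y$, and fix $k \geq 1$. For a tuple $A = (A_1,\dots,A_k)$ of Borel sets, let $\cS_A$ be the relation generated by the pairs $(y,g_iy)$ with $i \leq k$ and $y \in A_i$. Let $Y_A$ be the Borel set of all $y \in A_1 \cap \dots \cap A_k$ whose $\cS_A$-class is finite.

We claim that $\sup_{A \in \cA^k} \nu(Y_A) = 1$ whenever $\cR$ is $\nu$-hyperfinite. By (H1), $\cR$ is hyperfinite on an invariant $\nu$-conull set. Hence there are Borel subrelations $\cS \subset \cR$ with finite classes such that $\nu(Y_A)$ is as close to $1$ as we like, where $A_i = \{ y : (y,g_iy) \in \cS\}$. Choose $A^{(m)} \in \cA^k$ with $\sum_m \nu^*(A_i \triangle A_i^{(m)}) < \infty$ for all $i \leq k$. For $\nu$-almost every $y$, the sets $A_i^{(m)}$ and $A_i$ agree on any given finite subset of the $\cR$-class of $y$ as soon as $m$ is large. So almost every $y \in Y_A$ lies in $Y_{A^{(m)}}$ for all large $m$. The claim follows.

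Enumerate $\cA^k$ and let $A(w)$ be the first tuple such that $\mu_w(Y_{A(w)}) > 1 - 1/k$, or the tuple of empty sets if there is none. This is a Borel function of $w$. Put $B_i = \{ y : y \in A_i(\pi(y))\}$. Since $\pi$ is invariant, $Y_B$ and $Y_{A(w)}$ have the same intersection with $\pi^{-1}(w)$. Therefore $\mu(Y_B) \geq 1 - 1/k$. Let $\cS_k$ be the relation that agrees with $\cS_B$ on the finite $\cS_B$-classes and with equality elsewhere. It has finite classes, and it contains $(y,g_iy)$ for all $y \in Y_B$ and $i \leq k$. Now apply Lemma \ref{lemma:approximation} with $D_k = Y$.
\end{proof}

If $\cR$ is not $\mu$-hyperfinite, then it is not $\mu^*$-hyperfinite. Applying Lemma \ref{lemma:fibers} to the ergodic decomposition of $\mu^*$ (see \cite{GS00}), we obtain the following fact.

\begin{itemize}
\item[(H5)] If $\cR$ is not measure hyperfinite, there is an ergodic quasi-invariant measure $\mu$ such that $\cR$ is not $\mu$-hyperfinite. Such a measure is nonatomic.
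\end{itemize}

\subsection{Strong ergodicity}
Let $\mu$ be quasi-invariant for $\cR$ and let $[\cR]$ be the full group. A sequence of Borel sets $(A_n)_n$ is \emph{almost invariant} if $\mu(A_n \triangle \theta A_n) \to 0$ for all $\theta \in [\cR]$. The measure $\mu$ is \emph{strongly ergodic} if $\mu(A_n)(1-\mu(A_n)) \to 0$ for every such sequence. This property implies ergodicity, depends only on the class of $\mu$, and passes to restrictions to nonnull sets.

\begin{theorem}[{\cite[Theorem A]{HMV19}}]\label{theorem:gap}
Let $\mu$ be strongly ergodic for $\cR$. Assume that $\mu$ is invariant, or that no $\sigma$-finite measure equivalent to $\mu$ is invariant. Then there are $\kappa > 0$ and $\theta_1,\dots,\theta_m \in [\cR]$ such that
\begin{equation}\label{eq:gap}
\Big\| f - \int f \rd\mu \Big\|_2^2 \leq \kappa \sum_{k=1}^m \| f \circ \theta_k - f\|_2^2 \quad \text{for all } f \in \rL^2(\mu).
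\end{equation}
\end{theorem}

Summing over coordinates, we see that \eqref{eq:gap} also holds for functions with values in a separable Hilbert space. We will also need the easy half of the characterization of strong ergodicity by hyperfinite quotients \cite{JS87}.

\begin{lemma}\label{lemma:JS}
Let $\mu$ be an ergodic quasi-invariant measure for $\cR$ that is not strongly ergodic. Then there are an invariant conull Borel set $Y'$ and a homomorphism $\pi : Y' \to 2^\N$ from $\cR|_{Y'}$ to $E_0$ such that the preimage of every $E_0$-class is null.
\end{lemma}

\begin{proof}
After passing to a subsequence of a nontrivial almost invariant sequence, we have $\delta > 0$ and Borel sets $A_n$ such that $\delta \leq \mu(A_n) \leq 1-\delta$ and $\sum_n \mu(A_n \triangle g_i^{-1}A_n) < \infty$ for all $i$. Put $\pi = (\mathbf 1_{A_n})_n$. The set $Y'$ of all $y$ such that $(\pi(g_iy),\pi(y)) \in E_0$ for all $i$ is invariant and conull. If the preimage of the class of some $w \in 2^\N$ were nonnull, it would be conull by ergodicity. We would then have $\mu(A_n) - w_n \to 0$, which is impossible.
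\end{proof}

\section{Spectral gap and a profinite action}\label{section:profinite}

Let $\Gamma = \F_2$ be freely generated by $a$ and $b$. Put $S = \{a,a^{-1},b,b^{-1}\}$ and let $|\cdot|$ be the word length. Put $\Gamma_0 = \Gamma$, and let $\Gamma_{n+1}$ be the subgroup generated by the squares of the elements of $\Gamma_n$. These subgroups are normal in $\Gamma$ and have trivial intersection, and $\Gamma_n/\Gamma_{n+1}$ is a finite elementary abelian $2$-group. The group $\Gamma$ acts freely by left translations on the compact group
$$Z = \varprojlim_n \Gamma/\Gamma_n .$$
Let $\cE_Z$ be the orbit relation. For $z, z' \in Z$, put
$$d_n(z,z') = \min\{ |\gamma| : \gamma z \text{ and } z' \text{ have the same image in } \Gamma/\Gamma_n\}.$$
The sequence $d_n(z,z')$ is nondecreasing. Since the balls of $\Gamma$ are finite, it is bounded if and only if $z' \in \Gamma z$.

By \cite[Theorem 1.4]{AGS12}, the Cayley graphs of the groups $\Gamma/\Gamma_n$ embed coarsely into a Hilbert space $H$, uniformly in $n$. In other words, there are maps $f_n : Z \to H$ that factor through $\Gamma/\Gamma_n$, and nondecreasing functions $\rho_\pm : [0,\infty) \to [0,\infty)$ with $\lim_{r \to \infty}\rho_-(r) = \infty$, such that
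\begin{equation}\label{eq:coarse}
\rho_-(d_n(z,z')) \leq \|f_n(z) - f_n(z')\| \leq \rho_+(d_n(z,z'))
\end{equation}
for all $n$ and all $z,z' \in Z$.

The main result of this section says that strongly ergodic relations cannot tell $\cE_Z$ from a hyperfinite relation.

\begin{theorem}\label{theorem:profinite}
Let $\cR$ be a relation on $Y$ with a strongly ergodic measure $\mu$. Then every homomorphism $\varphi : Y \to Z$ from $\cR$ to $\cE_Z$ maps a conull set into a single $\Gamma$-orbit.
\end{theorem}

\begin{proof}
By ergodicity, it suffices to find an orbit whose preimage is nonnull. If there is an invariant $\sigma$-finite measure equivalent to $\mu$, we restrict $\cR$ to a set on which that measure is finite and nonzero, and we normalize it. We may therefore assume that Theorem \ref{theorem:gap} applies. Let $\kappa$ and $\theta_1,\dots,\theta_m$ be as in that theorem, and write $\varphi(\theta_k y) = \gamma_k(y) \varphi(y)$ with $\gamma_k : Y \to \Gamma$ measurable.

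For $t > 0$, the kernel
$$K_{n,t}(z,z') = \exp\big(-t\|f_n(z) - f_n(z')\|^2\big)$$
is positive definite, by Schoenberg's theorem. It factors through the finite set $\Gamma/\Gamma_n$. So there is a locally constant map $\xi$ from $Z$ to the unit sphere of a Euclidean space such that $\|\xi(z)-\xi(z')\|^2 = 2(1-K_{n,t}(z,z'))$. We apply \eqref{eq:gap} to $\xi \circ \varphi$. Since $d_n(z,\gamma z) \leq |\gamma|$, the upper bound in \eqref{eq:coarse} gives
\begin{equation}\label{eq:poincare}
\begin{split}
\iint \big(1 - K_{n,t}(\varphi(y),&\varphi(y'))\big) \rd\mu(y) \rd\mu(y') \\
&\leq 2\kappa \sum_{k=1}^m \int \big(1 - e^{-t \rho_+(|\gamma_k(y)|)^2}\big) \rd\mu(y).
\end{split}
\end{equation}
The right hand side does not depend on $n$, and it tends to $0$ as $t \to 0$. Fix $t > 0$ for which it is at most $1/2$.

Suppose that every orbit has null preimage. By Fubini's theorem, $\varphi(y') \notin \Gamma\varphi(y)$ for almost every pair $(y,y')$. For such a pair we have $d_n(\varphi(y),\varphi(y')) \to \infty$, so $K_{n,t}(\varphi(y),\varphi(y')) \to 0$ by the lower bound in \eqref{eq:coarse}. The left hand side of \eqref{eq:poincare} then tends to $1$ as $n \to \infty$, a contradiction.
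\end{proof}

\section{An extension that is expansive along tripods}\label{section:extension}

\subsection{Construction}
Fix a prime $q \geq 5$. Let $\Z_q$ be the ring of $q$-adic integers, with its absolute value $|\cdot|_q$ and its Haar probability measure. Every element of $\Z_q$ can be written uniquely as $c + qv$ with a \emph{digit} $c \in \{0,\dots,q-1\}$ and $v \in \Z_q$.

We first embed $Z$ into $\Z_q$. Refine the chain $(\Gamma_n)_n$ to a chain of subgroups $\Gamma = \Lambda_0 > \Lambda_1 > \cdots$ in which each step has index $2$. Then $Z = \varprojlim_k \Gamma/\Lambda_k$. For every left coset of $\Lambda_k$, label the two cosets of $\Lambda_{k+1}$ that it contains by $0$ and $1$. Let $z_k \in \{0,1\}$ be the label of the image of $z \in Z$ in $\Gamma/\Lambda_{k+1}$, and put
$$p(z) = \sum_{k \geq 0} z_k q^k \in \Z_q.$$
The map $p$ is continuous and injective. For $z \neq z'$, we have $|p(z)-p(z')|_q = q^{-k}$, where $k$ is the largest index such that $z$ and $z'$ have the same image in $\Gamma/\Lambda_k$. Consequently
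\begin{equation}\label{eq:isometric}
|p(\gamma z) - p(\gamma z')|_q = |p(z) - p(z')|_q \quad \text{for all } \gamma \in \Gamma \text{ and } z,z' \in Z.
\end{equation}

Put $X = \Z_q \times \Z_q \times Z$ and let $\pr : X \to Z$ be the projection. Fix a bijection $s \mapsto \ell_s$ from $S$ onto $\{0,1,2,3\}$. Since $q \geq 5$, the difference $\ell_s - \ell_{s'}$ is a unit of $\Z_q$ whenever $s \neq s'$. For $x = (u,v,z) \in X$ and $s \in S$, put
$$m_s(x) = u + \ell_s v + \ell_s^2\, p(z).$$
These are four values of a quadratic polynomial, so that any three of them determine $x$, as in a Reed--Solomon code. We define $sx = (u',v',sz)$ by the two equations
\begin{equation}\label{eq:action}
m_s(u,v,z) = c + qv' \quad \text{and} \quad m_{s^{-1}}(u',v',sz) = c + qv,
\end{equation}
where $c = c(s,x)$ is a digit. The first equation determines $c$ and $v'$, and the second one then determines $u'$.

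\begin{proposition}\label{proposition:action}
The equations \eqref{eq:action} define a free continuous action $\Gamma \curvearrowright X$ for which $\pr$ is equivariant. This action preserves the product $\mu_X$ of the three Haar measures. Moreover, $c(s^{-1},sx) = c(s,x)$ for all $s \in S$ and $x \in X$.
\end{proposition}

\begin{proof}
The map $x \mapsto sx$ is continuous. The two equations are interchanged when we interchange $(s,x)$ and $(s^{-1},sx)$. Hence $s^{-1}(sx) = x$ and $c(s^{-1},sx) = c(s,x)$. As $\Gamma$ is free on $a$ and $b$, we obtain an action. The projection is equivariant, and the action is free because $\Gamma \curvearrowright Z$ is free.

For fixed $z$, the map $(u,v) \mapsto (u',v')$ is the composition of three maps: the shear $(u,v) \mapsto (m_s(u,v,z),v)$, the baker's transformation $(c+qv',v) \mapsto (c+qv,v')$, and the inverse of the shear $(u',v') \mapsto (m_{s^{-1}}(u',v',sz),v')$. Each of them preserves the Haar measure of $\Z_q^2$. So $\mu_X$ is invariant.
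\end{proof}

We let $\cE = \cE_q$ be the orbit relation of this action. By (H4), it is not measure hyperfinite.

\begin{proof}[Proof of Theorem \ref{main:noSE}]
Let $\mu$ be strongly ergodic for $\cR \preceq \cE$, and choose $\theta \in \Hom(\cR,\mu;\cE)$. By Theorem \ref{theorem:profinite}, the homomorphism $\pr \circ \theta$ takes almost all of its values in a single orbit $\Gamma z_0$. Since $\Gamma \curvearrowright Z$ is free, for almost every $y$ the orbit $\Gamma\theta(y)$ contains exactly one point of $\pr^{-1}(z_0)$. This point is an $\cR$-invariant Borel function of $y$, so it is almost everywhere constant. Thus $\theta$ maps a conull set into a single orbit. As $\theta$ is countable-to-one, $\mu$ is carried by a countable set.
\end{proof}

\subsection{Tripods}
We view $\Gamma$ as a $4$-regular tree with edges $\{\gamma, s\gamma\}$, $s \in S$. Define a finite coloring of $X$ by
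$$\chi(u,v,z) = (u,v,p(z)) \bmod q \ \in (\Z/q\Z)^3.$$
Note that $\chi(x)$ determines the four digits $c(s,x)$, $s \in S$.

\begin{theorem}\label{theorem:tripod}
Let $x,x' \in X$ and let $T \subset \Gamma$ be a subtree with at least three ends. If $\chi(\gamma x) = \chi(\gamma x')$ for all $\gamma \in T$, then $x = x'$.
\end{theorem}

\begin{proof}
We may assume that $T$ is a \emph{tripod}, that is, the union of three infinite rays that start at a vertex $\gamma_0$ and are otherwise disjoint. Every vertex of $T$ then has at least two neighbors in $T$.

For $\gamma \in T$, write $\gamma x = (u,v,z)$ and $\gamma x' = (u',v',z')$, and put
$$U_\gamma = u-u', \qquad V_\gamma = v-v', \qquad P_\gamma = p(z)-p(z').$$
By \eqref{eq:isometric}, the number $\delta = |P_\gamma|_q$ does not depend on $\gamma$. Put $M = \sup_{\gamma \in T} |V_\gamma|_q \leq 1$.

Let $\gamma$ and $s\gamma$ be in $T$. Since $c(s,\gamma x) = c(s,\gamma x')$, the first equation in \eqref{eq:action} gives
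\begin{equation}\label{eq:edge}
U_\gamma + \ell_s V_\gamma + \ell_s^2 P_\gamma = q V_{s\gamma}.
\end{equation}
If $s\gamma$ and $s'\gamma$ are two distinct neighbors of $\gamma$ in $T$, we subtract the two instances of \eqref{eq:edge} and divide by the unit $\ell_s - \ell_{s'}$. This yields
\begin{equation}\label{eq:two}
|V_\gamma + (\ell_s + \ell_{s'}) P_\gamma|_q \leq M/q.
\end{equation}
By the ultrametric inequality, $|V_\gamma|_q \leq \max(\delta, M/q)$ for every $\gamma \in T$. Hence $M \leq \max(\delta,M/q)$, which forces $M \leq \delta$.

Let $s\gamma_0$, $s'\gamma_0$ and $s''\gamma_0$ be the three neighbors of $\gamma_0$ in $T$. Comparing \eqref{eq:two} for the pairs $(s,s')$ and $(s,s'')$, we get
$$\delta = |(\ell_{s'} - \ell_{s''}) P_{\gamma_0}|_q \leq M/q \leq \delta/q.$$
So $\delta = 0$ and $M = 0$. Then \eqref{eq:edge} gives $U_{\gamma_0} = 0$. Since $p$ is injective, we have $\gamma_0 x = \gamma_0 x'$, and therefore $x = x'$.
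\end{proof}

\subsection{Separability of the space of homomorphisms}
Consider the Borel graph on $X \times X$ in which $(x,x')$ is joined to $(sx,sx')$, for $s \in S$, whenever $\chi(x) = \chi(x')$ and $\chi(sx) = \chi(sx')$. Let $\cT$ be its connectedness relation. The graph is locally finite, and it is acyclic because the action is free. The diagonal $\Delta \subset X \times X$ is $\cT$-invariant. By Theorem \ref{theorem:tripod}, every component outside $\Delta$ has at most two ends. From (H3) we conclude that
\begin{equation}\label{eq:offdiagonal}
\cT \text{ is hyperfinite on } (X \times X) \setminus \Delta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main:separable}]
Let $Y$ be the domain of $\cS$ and let $(g_i)_i$ enumerate a group that generates $\cS$. For $\gamma \in \Gamma$, let $[e,\gamma]$ be the vertex set of the geodesic from $e$ to $\gamma$. Let $\Sigma$ be the countable set of pairs that consist of an element $\gamma \in \Gamma$ and a map $[e,\gamma] \to (\Z/q\Z)^3$.

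For $\varphi \in \Hom(\cS,\mu;\cE)$ and $i \geq 1$, define a measurable map $r_i^\varphi : Y \to \Sigma$ by
$$r_i^\varphi(y) = \Big(\gamma, \big(\chi(h\varphi(y))\big)_{h \in [e,\gamma]}\Big), \quad \text{where } \varphi(g_iy) = \gamma\varphi(y).$$
The sequence $r^\varphi = (r_i^\varphi)_i$ belongs to $\rL^0(Y,\mu;\Sigma)^\N$, which is separable and metrizable for convergence in measure of each coordinate. So there is a countable set of homomorphisms $\psi$ such that the sequences $r^\psi$ are dense among all the $r^\varphi$. It thus suffices to prove that $r^{\varphi_n} \to r^\varphi$ implies $d_\mu(\varphi_n,\varphi) \to 0$.

Suppose that this fails. After passing to a subsequence, there is $\delta > 0$ such that the sets $D_n = \{\varphi_n \neq \varphi\}$ have measure at least $\delta$. Discarding an invariant null set, we may assume that $\varphi$ and all the $\varphi_n$ are defined on $Y$. Put $\Phi_n = (\varphi,\varphi_n) : Y \to X \times X$ and
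$$\cS_n = \{ (y,y') \in \cS : (\Phi_n(y),\Phi_n(y')) \in \cT\}.$$
The map $\Phi_n$ is a countable-to-one homomorphism from $\cS_n$ to $\cT$, and it sends $D_n$ into the complement of $\Delta$. By \eqref{eq:offdiagonal} and (H1), $\cS_n$ is hyperfinite on $D_n$.

If $r_i^{\varphi_n}(y) = r_i^\varphi(y)$, then the same $\gamma$ moves both coordinates of $\Phi_n(y)$ to those of $\Phi_n(g_iy)$, and the colors of the two coordinates agree along $[e,\gamma]$. Hence $(y,g_iy) \in \cS_n$. It follows that $\mu(\{y : (y,g_iy) \notin \cS_n\}) \to 0$ for every $i$. By Lemma \ref{lemma:approximation}, $\cS$ is hyperfinite on a nonnull Borel set. The saturation of this set is conull, so $\cS$ is $\mu$-hyperfinite by (H1). This is a contradiction.
\end{proof}

\section{Absence of minimal equivalence relations}

\begin{proof}[Proof of Theorem \ref{main:splitting}]
By (H5), there is a nonatomic ergodic quasi-invariant measure $\mu$ such that $\cR$ is not $\mu$-hyperfinite. By Theorem \ref{main:noSE}, it is not strongly ergodic. Using Lemma \ref{lemma:JS} and the assumption $\cR \preceq \cE$, we find an invariant conull Borel set $Y'$ on which the following two maps are defined:
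\begin{itemize}
\item a homomorphism $\pi : Y' \to 2^\N$ from $\cR$ to $E_0$ for which every $E_0$-class has null preimage;
\item a countable-to-one homomorphism $\theta : Y' \to X$ from $\cR$ to $\cE$.
\end{itemize}
The preimages under $\pi$ of the $E_0$-classes are pairwise disjoint invariant Borel sets. Let $(B_i)_{i \in I}$ list those on which $\cR$ is not measure hyperfinite. Then $(\rm i)$ holds by definition.

We show that $I$ is uncountable. Otherwise, $Y'' = Y' \setminus \bigcup_i B_i$ is an invariant conull Borel set. On $Y''$, put
$$\pi_n(y) = (\pi(y)_k)_{k \geq n} \quad \text{and} \quad \cR_n = \{(y,y') \in \cR|_{Y''} : \pi_n(y) = \pi_n(y')\}.$$
The map $\pi_n$ is $\cR_n$-invariant, and each of its fibers is contained in the preimage of a single $E_0$-class. So $\cR_n$ is measure hyperfinite on every fiber of $\pi_n$. By Lemma \ref{lemma:fibers}, $\cR_n$ is $\mu$-hyperfinite. The relations $\cR_n$ increase to $\cR|_{Y''}$, so (H2) shows that $\cR$ is $\mu$-hyperfinite, a contradiction.

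We now prove $(\rm ii)$. Let $\cS$ be a relation that is not measure hyperfinite. By (H5), choose an ergodic quasi-invariant measure $\nu$ such that $\cS$ is not $\nu$-hyperfinite. Let $J$ be the set of all $i \in I$ such that $\cS \preceq \cR|_{B_i}$. For $j \in J$, choose a countable-to-one homomorphism $\psi_j$ from $\cS$ to $\cR|_{B_j}$, defined on an invariant $\nu$-conull Borel set. Put
$$\varphi_j = \theta \circ \psi_j \in \Hom(\cS,\nu;\cE).$$
By the Lusin--Novikov theorem, $Y'$ is a union of Borel sets $Y_k$, $k \in \N$, on each of which $\theta$ is injective. Fix $i \in J$ and $k \in \N$. The sets
$$\{ w : \varphi_j(w) = \varphi_i(w) \text{ and } \psi_j(w) \in Y_k\}, \quad j \in J,$$
are pairwise disjoint. Indeed, for $w$ in the set of index $j$, the point $\psi_j(w) \in B_j$ is the unique point of $Y_k$ that $\theta$ sends to $\varphi_i(w)$, and this determines $j$. So only countably many of these sets are nonnull. Letting $k$ vary, we see that for each $i \in J$, only countably many $j \in J$ satisfy $d_\nu(\varphi_i,\varphi_j) < 1$.

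By Theorem \ref{main:separable}, the space $\Hom(\cS,\nu;\cE)$ is covered by countably many sets of diameter less than $1$. Each of them contains $\varphi_j$ for only countably many $j$. Hence $J$ is countable. The last assertion of the theorem is the case $\cS = \cR$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main:basis}]
Let $\leq$ denote either measure reducibility or Borel reducibility. Let $\cR \leq \cE$ be a relation that is not measure hyperfinite. Theorem \ref{main:splitting} gives an invariant Borel set $B$ such that $\cR|_B$ is not measure hyperfinite and $\cR \not\preceq \cR|_B$. We have $\cR|_B \leq \cR$ and $\cR \not\leq \cR|_B$. So $\cR$ is not minimal, which proves the first assertion.

Let $\mathcal B$ be a basis for $\leq$. It contains some $\cR_0 \leq \cE$. Given $\cR_n \in \mathcal B$ with $\cR_n \leq \cE$, choose $B$ as above for $\cR_n$, and then choose $\cR_{n+1} \in \mathcal B$ with $\cR_{n+1} \leq \cR_n|_B$. The sequence $(\cR_n)_n$ is strictly decreasing. In particular, $\mathcal B$ is not an antichain, and $\mathcal B \setminus \{\cR_0\}$ is still a basis.
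\end{proof}

\section{Actions of arbitrary nonamenable groups}

A branching random walk with small spectral radius is transient \cite{BP94}. Berendschot and Vaes \cite{BV22} used independent random labels in this way to map Bernoulli actions of free groups into arbitrary nonamenable groups. The digits $c(s,x)$ are not jointly independent. They are however independent along every geodesic, and this is all that the argument requires.

\begin{lemma}\label{lemma:independent}
Let $s_n \cdots s_1$ be a reduced word in $S$. For $x \in X$, put $x_0 = x$, $x_i = s_i x_{i-1}$ and $c_i = c(s_i,x_{i-1})$. Under $\mu_X$, the digits $c_1,\dots,c_n$ are independent and uniformly distributed.
\end{lemma}

\begin{proof}
Let $v_i$ be the second coordinate of $x_i$. We condition throughout on $v_0$ and $\pr(x)$. We prove the following two statements by induction on $i \geq 1$:
\begin{itemize}
\item[$(\rm a)$] $(c_1,\dots,c_i,v_i)$ is uniformly distributed on $\{0,\dots,q-1\}^i \times \Z_q$.
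\item[$(\rm b)$] $v_{i-1} = \alpha_i v_i + \beta_i$, where $\alpha_i,\beta_i \in \Z_q$ depend only on $c_1,\dots,c_i$.
\end{itemize}
For $i = 1$, the element $c_1 + qv_1 = m_{s_1}(x)$ is a translate of the first coordinate of $x$, which gives $(\rm a)$. For $(\rm b)$, take $\alpha_1 = 0$ and $\beta_1 = v_0$.

Assume that both statements hold for some $i < n$. Since the word is reduced, $\varepsilon_i = \ell_{s_{i+1}} - \ell_{s_i^{-1}}$ is a unit. By \eqref{eq:action}, we have $m_{s_i^{-1}}(x_i) = c_i + qv_{i-1}$. Hence, for some $k_i \in \Z_q$ that depends only on $\pr(x)$,
\begin{align*}
c_{i+1} + qv_{i+1} = m_{s_{i+1}}(x_i) &= c_i + qv_{i-1} + \varepsilon_i v_i + k_i \\
&= (\varepsilon_i + q\alpha_i) v_i + (c_i + q\beta_i + k_i).
\end{align*}
The coefficient of $v_i$ is a unit. So, given $c_1,\dots,c_i$, the element $c_{i+1}+qv_{i+1}$ is Haar distributed. This is $(\rm a)$ for $i+1$. Solving for $v_i$ gives $(\rm b)$ for $i+1$.
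\end{proof}

\begin{proof}[Proof of Corollary \ref{main:groups}]
Let $G$ be a nonamenable countable group and $\lambda$ its left regular representation. By Kesten's theorem \cite{Ke59}, after taking a convolution power, there is a finitely supported probability measure $\eta$ on $G$ with $\|\lambda(\eta)\| < 1/4$. Approximate $\eta$ in $\ell^1(G)$ by a probability measure whose weights are multiples of $1/q$, for a large prime $q$. We obtain elements $h_0,\dots,h_{q-1} \in G$, not necessarily distinct, such that
$$\rho := \Big\| \frac1q \sum_{c=0}^{q-1} \lambda(h_c) \Big\| < \frac13.$$
We use this prime in the construction of $X$ and $\cE$.

Let $\omega : \Gamma \times X \to G$ be the Borel cocycle determined by $\omega(s,x) = h_{c(s,x)}$ for $s \in \{a,b\}$. By Proposition \ref{proposition:action}, we have $\omega(s,x) = h_{c(s,x)}^{-1}$ for $s \in \{a^{-1},b^{-1}\}$. By Lemma \ref{lemma:independent}, the law of $\omega(\gamma,\cdot)$ is a convolution of $|\gamma|$ measures, each of which has norm $\rho$ in the regular representation. For every $g \in G$, we therefore have
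$$\sum_{\gamma \in \Gamma} \mu_X(\{x : \omega(\gamma,x) = g\}) \leq \sum_{\gamma \in \Gamma} \rho^{|\gamma|} = 1 + \sum_{n \geq 1} 4 \cdot 3^{n-1}\rho^n < \infty.$$
So the Borel set $X_0$ of all $x$ such that $\gamma \mapsto \omega(\gamma,x)$ is finite-to-one is conull. It is $\Gamma$-invariant by the cocycle identity.

Let $\Gamma$ act on $X_0 \times G$ by $\gamma(x,g) = (\gamma x,\omega(\gamma,x)g)$. Each orbit meets each set $X_0 \times \{g\}$ in finitely many points. Fix an enumeration of $G$ and a Borel linear order on $X_0$. In each orbit, select the least point among those whose second coordinate comes first in the enumeration. This gives a Borel transversal, so $\Omega = (X_0 \times G)/\Gamma$ is a standard Borel space.

The formula $g \cdot [x,h] = [x,hg^{-1}]$ defines a Borel action $G \curvearrowright \Omega$. It is free because $\Gamma \curvearrowright X$ is free. Let $\cR$ be its orbit relation. Two points $[x,h]$ and $[x',h']$ are $\cR$-equivalent if and only if $x' \in \Gamma x$. Thus $x \mapsto [x,e]$ is a Borel reduction of $\cE|_{X_0}$ to $\cR$, and the first coordinate of the selected point is a Borel reduction of $\cR$ to $\cE$. By (H4) and the first reduction, $\cR$ is not measure hyperfinite. By the second one, Theorem \ref{main:noSE} and Corollary \ref{main:basis} apply to $\cR$.
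\end{proof}

\end{document}
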